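\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}[Definition]{Remark}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\NN}{\mathbb N}
\newcommand{\HH}{\mathrm H}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\divv}{\operatorname{div}}

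\title[Algebraic Hyperbolicity of Adjoint Divisors]
{Algebraic Hyperbolicity of Adjoint Divisors with an Asymptotically Optimal Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C20, 14J70, 14F18, 32Q45}
\keywords{Algebraic hyperbolicity, adjoint linear systems, log canonical
centers, Zariski decomposition}

\begin{document}

\begin{abstract}
Let \(L\) be any ample divisor on a smooth complex projective
\(n\)-fold \(X\). We show that a very general member of \(|K_X+mL|\) is
algebraically hyperbolic for \(m\ge3n+O((n\log n)^{2/3})\). This is the
conjecture of Moraga and Yeong up to a term of lower order, and the
coefficient \(3\) is optimal. In large dimension we obtain their exact
bound \(3n+1\) whenever \(X\) contains no line.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the genus of curves on divisors in adjoint linear
systems. Let \(X\) be a smooth complex projective variety of dimension
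\(n\ge2\), and let \(L\) be an ample divisor. Moraga and Yeong
conjecture that a very general \(D\in|K_X+(3n+1)L|\) is algebraically
hyperbolic \cite[Conjecture 1.1]{MY}. This means that, for some
\(\varepsilon>0\), every nonconstant map \(p:C\to D\) from a smooth
projective curve satisfies \(2g(C)-2\ge\varepsilon\deg p^*L\).

For \(X=\PP^n\) this is the theorem of Clemens and Ein on hypersurfaces
of degree \(2n\) \cite{Cle,Ein}, later sharpened by Voisin \cite{Voi}.
The conjecture is known for toric varieties \cite{MY} and for spherical
varieties with smooth orbit closures \cite{KS}. Varieties with nef
tangent bundle and abelian varieties are studied in \cite{IMRY,Cau}. On
an arbitrary \(X\), Brotbek proves hyperbolicity for general members of
a multiple of \(L\) that depends on \((X,L)\) \cite{Bro}. None of these
results gives a bound in terms of \(n\) alone for all \((X,L)\). The
obstacle is that \(L\) need not have any sections, whereas the classical
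argument multiplies equations by linear forms.

\subsection*{Main results}
Define
\[
 T_n=\min_{3\le q\le n+1}\Bigl\{(n+1)\bigl(6n^2(n+1)\bigr)^{1/q}
 +\sum_{d=4}^q d\,(6n^2)^{1/(d-1)}+9n^{2/3}+q\Bigr\}.
\]
An integer \(q\) of order \((n\log n)^{1/3}\) gives
\(T_n=n+O((n\log n)^{2/3})\).

\begin{Theorem}\label{thm:main}
Let \(m\ge T_n+2n+5\) be an integer, and let \(D\in|K_X+mL|\) be very
general. Then every nonconstant map \(p:C\to D\) from a smooth
projective curve satisfies
\begin{equation}\label{eq:genus}
 2g(C)-2\ge\deg p^*L.
\end{equation}
\end{Theorem}

The threshold is \(3n+O((n\log n)^{2/3})\), so this settles the
asymptotic form of the conjecture. The coefficient \(3\) cannot be
lowered: for \(X=\PP^n\) and \(m=3n-2\), the divisors have degree
\(2n-3\) and contain lines. We have not optimized the error term. For
\(n=3,10,100\) the theorem applies with \(m=57,195,1332\), respectively.

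The main step is an inequality in which no divisor appears. Put
\(N=K_X+mL\) and \(W=\HH^0(X,N)\).

\begin{Definition}
An \emph{evaluation quotient} along \(p:C\to X\) is a locally free
quotient \(Q\) of \(W\otimes\OO_C\) through which the evaluation map
\(W\otimes\OO_C\to p^*N\) factors.
\end{Definition}

\begin{Theorem}\label{thm:height}
Let \(m>T_n+(3n+7)/2\). Let \(p:C\to X\) be a nonconstant map from a
smooth projective curve of genus \(g\), put \(e=\deg p^*L\), and assume
\(2g-2\le e\). Every evaluation quotient of rank at most \(n-1\)
satisfies
\[
 \deg Q\ge\min\Bigl\{n+2,\ \frac{m-T_n-1}2,\ m-T_n-n\Bigr\}\,e.
\]
\end{Theorem}

A curve on a very general divisor moves with every variation of the
equation. Its first-order deformations give an evaluation quotient of
degree at most \(2g-2+(n+1)e\), and Theorem~\ref{thm:main} follows by
comparison. This part goes back to \cite{Cle,Ein,Voi}. For \(\PP^n\),
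its formulation as two bounds on one degree appears in
\cite[\S2.1]{GHX}.

To prove Theorem~\ref{thm:height} we mark \(3ne\) general points on the
graph \(\Gamma\subset X\times C\), and spend about \(nL\) on a divisor
that is singular at them. Here we adapt the exponential minimization
from OpenAI's proof of Fujita's freeness conjecture \cite{OAI}. There
are two outcomes. Either the marked points impose independent conditions
on an adjoint system, which forces \(\deg Q\) to be large, or \(\Gamma\)
lies in a log canonical center of dimension at most two. On that center
about \(2nL\) remains, and Zariski decomposition gives a sharp bound for
\(\deg Q\).

We use the terminology of \cite{Laz}, and count the ambient variety as
an lc center. The following facts are standard; \(Y\) is smooth and
projective.

\begin{enumerate}
\item[(V)] Let \(\pi:Y\to C\) be surjective, \(A\) a divisor, and
\(\Theta\) a \(\QQ\)-divisor with simple normal crossing (snc) support.
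Put \(\mathcal F=\OO_Y(K_{Y/C}+A-\lfloor\Theta\rfloor)\). If
\(A-\Theta\) is \(\pi\)-nef and \(\pi\)-big, then
\(R^1\pi_*\mathcal F=0\) \cite[\S9.1]{Laz}. If \(A-\Theta\) is nef and
big, then \(\pi_*\mathcal F\) is nef \cite[Theorem 21.1]{HPS}.
\item[(S)] For algebraic families of nonzero ideals \(\mathfrak b_j\) on
\(Y\) and fixed real \(c_j\ge0\), the parameters and points at which
\((Y,\prod\mathfrak b_j^{c_j})\) is not lc form a Zariski closed set.
Indeed, the threshold is constructible by generic resolution, and lower
semicontinuous \cite{DK}.
\item[(C)] Let \(\Theta\) be an effective \(\QQ\)-divisor with
\((Y,\Theta)\) lc at the generic point \(\eta\) of a subvariety \(Z\).
There is a smallest lc center \(V\supset Z\), and it is normal at
\(\eta\) \cite[1.5, 1.6]{Kaw97}. If \(V\ne Y\), one can \emph{break
ties} \cite[8.7.1]{Kol}: there is a divisor
\((1-\varepsilon)\Theta+\Theta'\), with \(\varepsilon\) and the class of
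\(\Theta'\ge0\) arbitrarily small, which is lc at \(\eta\) and has
exactly one lc place whose center contains \(Z\). That center is \(V\).
\end{enumerate}

\subsection*{Application to varieties without lines}
A \emph{line} is a rational curve of \(L\)-degree one. The union of all
lines is a closed subset \(X_1\subset X\). Away from it a smaller
multiple suffices.

\begin{Theorem}\label{thm:lines}
Let \(m>T_n+(3n+7)/2\), and let \(D\in|K_X+mL|\) be very general. Then
\eqref{eq:genus} holds for every nonconstant \(p:C\to D\) with
\(p(C)\not\subset X_1\). In particular, there is an absolute constant
\(n_0\) such that \cite[Conjecture 1.1]{MY} holds, with the exact bound
\(3n+1\), for every \((X,L)\) of dimension \(n\ge n_0\) that contains no
line.
\end{Theorem}

\section{Families of Curves}

In all three theorems \(N\) is globally generated, by \cite{Han} or
\cite{OAI}.

\begin{Lemma}\label{lem:upper}
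Let \(s\in W\) be very general, and let \(p:C\to\{s=0\}\) be a
nonconstant map of genus \(g\) and \(L\)-degree \(e\). There is an
evaluation quotient \(Q\) of rank at most \(n-1\) with
\[
 \deg Q\le2g-2+(n+1)e.
\]
If \(p(C)\not\subset X_1\), then moreover \(\deg Q\le2g-2+(n+1)e/2\).
\end{Lemma}

\begin{proof}
The triples \((s,C,p)\) form countably many algebraic families. By
Noetherian induction it is enough to treat the general member \(b\) of a
family \(\mathcal C\to B\) whose base is smooth, irreducible and
dominates \(W\). Let \(Z\) be a resolution of the closure of the image
of \(\mathcal C\to X\), and put \(k=\dim Z\). The indeterminacy locus of
\(\mathcal C\dashrightarrow Z\) has codimension at least two, so it
misses the general fiber \(C\). Let \(\tilde p:C\to Z\) be the induced
map, and let \(\cN\) be \(\tilde p^*T_Z/T_C\) modulo torsion. Then
\[
 \rank\cN=k-1,\qquad\deg\cN\le2g-2-\deg\tilde p^*K_Z.
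\]
The differential of the family gives a generically surjective map
\(T_bB\otimes\OO_C\to\cN\). Hence \(\cN\) is nef.

The map \(T_bB\to W\) is surjective. As in \cite[Lemma 2.3]{CH}, choose
a linear section of it, and let \(Q\) be the image of the resulting map
\(\xi:W\otimes\OO_C\to\cN\). Since \(s\) vanishes on \(C\), its
differential induces \(ds:\cN\to p^*N\). Differentiating the equation of
the family in a direction \(G\in W\) gives
\[
 p^*G+ds(\xi(G))=0.
\]
Thus \(Q\) is an evaluation quotient, and \(\deg Q\le\deg\cN\) because
\(\cN\) is nef.

The pullback of \(L\) to \(Z\) is nef and big. By vanishing,
\(h^0(K_Z+jL)\) is a nonzero polynomial of degree \(k\) in \(j\ge1\), so
it is positive for some \(j\le k+1\). The general curve is not contained
in the corresponding divisor. This gives
\(-\deg\tilde p^*K_Z\le(n+1)e\).

For the last assertion we may assume \(\deg\tilde p^*K_Z<0\). By the
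optimal form of bend-and-break \cite{JLR}, every point of
\(\tilde p(C)\) lies on a rational curve \(R\subset Z\) with
\[
 L\cdot R\le\frac{(k+1)e}{-\deg\tilde p^*K_Z}.
\]
Choose a point which does not map to \(X_1\) and at which the resolution
is an isomorphism. Then \(L\cdot R\ge2\), and the assertion follows.
\end{proof}

\section{Log Canonical Centers}

In this section \(Y\) is a smooth projective variety of dimension
\(\nu\), \(Z\subset Y\) is a subvariety with generic point \(\eta\), and
\(x_1,\ldots,x_r\in Z\) are closed points.

\begin{Definition}
An effective divisor \(\Theta\) is \emph{admissible} if \((Y,\Theta)\)
is lc at \(\eta\). In that case \(d(\Theta)\) is the least dimension of
an lc center containing \(Z\). An admissible divisor is
\emph{concentrated} if \((Y,\Theta)\) is lc at none of the \(x_i\).
\end{Definition}

We first describe a perturbation of monomial valuations. Fix an
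effective \(\QQ\)-divisor \(\Delta\), and write \(A(v)\) for the log
discrepancy with respect to \((Y,\Delta)\). On a log resolution of
\(\Delta\), take an snc divisor containing the exceptional locus and the
preimage of \(\Delta\). Let \(v\) be monomial along a stratum \(E\),
with positive weights on the components through \(E\). The trivial
valuation is allowed. Let \(V\) be the image of \(E\), and \(d=\dim V\).

Over a general \(z\in V\) there is a point \(y\in E\), lying on no other
component, with local coordinates \((u,t,\zeta)\) of the following kind.
The \(u_i\) define the components through \(E\), and
\(\zeta_1,\ldots,\zeta_d\) are functions on \(Y\) which restrict to
coordinates on \(V\) at \(z\). Then \(v(s)\) is the least \(u\)-weight
of a monomial in the Taylor series of \(s\) at \(y\). Giving each
\(\zeta_j\) the weight \(\varepsilon>0\) as well defines a valuation
\(v_{z,\varepsilon}\) with center \(z\), and
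\begin{equation}\label{eq:perturb}
 A(v_{z,\varepsilon})=A(v)+d\varepsilon.
\end{equation}

The first lemma is the specialization argument of Angehrn and Siu
\cite{AS}.

\begin{Lemma}\label{lem:AS}
Let \(\Delta\) be admissible, with smallest lc center \(V\supset Z\) of
dimension \(d\ge1\). Let \(D\) be an ample \(\QQ\)-divisor with
\(D^d\cdot V>rd^d\). There is an effective \(\Theta\sim_\QQ D\) such
that \(\Delta+\Theta\) is admissible, and either it is concentrated or
\(d(\Delta+\Theta)<d\).
\end{Lemma}

\begin{proof}
Take \(k\) large and divisible, and a subspace
\(U\subset\HH^0(Y,kD)\) mapping isomorphically to \(\HH^0(V,kD)\). For
general \(z_1,\ldots,z_r\in V\), a dimension count gives a nonzero
\(s\in U\) whose restriction has multiplicity greater than \(kd\) at
each \(z_i\). Put \(B=\divv(s)/k\). Apply \eqref{eq:perturb} to an lc
place with center \(V\), or to the trivial valuation if \(V=Y\). For
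small \(\varepsilon\) it shows that \((Y,\Delta+B)\) is not lc at
\(z_i\). By (S) and the properness of \(\PP(U)\), there is a nonzero
\(s\in U\) for which the same holds at \(x_1,\ldots,x_r\).

If \(\Delta+B\) is admissible, take \(\Theta=B\). Otherwise let
\(0\le c<1\) be maximal with \(\Delta+cB\) admissible. This pair has the
lc center \(V\), and also an lc center which contains \(Z\) and lies in
the support of \(B\). Since \(s|_V\ne0\), (C) gives
\(d(\Delta+cB)<d\). Complete \(cB\) by a general divisor in the class
\((1-c)D\).
\end{proof}

Iterating this lemma from dimension \(\nu\) has a quadratic cost. We
will reach a center of small dimension in one step instead. Assume that
\((Y,\Delta)\) is klt at \(\eta\). A \emph{test} is a quasi-monomial
valuation, possibly trivial, whose closed center contains \(Z\). The
next lemma is a form of the subadditivity of thresholds used by Xu and
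Zhuang \cite{XZ}.

\begin{Lemma}\label{lem:sum}
Let \(v,v'\) be tests, let \(s_j\) be finitely many nonzero sections of
a line bundle, and let \(0\le\lambda_j\le v(s_j)+v'(s_j)\) be rational.
There is a test \(v''\) with \(A(v'')\le A(v)+A(v')\) and
\(v''(s_j)\ge\lambda_j\) for all \(j\).
\end{Lemma}

\begin{proof}
We may assume that both tests are nontrivial and all \(\lambda_j>0\).
Put \(\alpha=A(v)+A(v')\). Choose \(M>0\) with every \(M/\lambda_j\)
integral, and let \(\mathfrak a_j\) be the ideal of
\(s_j^{M/\lambda_j}\). The summation formula \cite{JM} reads
\[
 \cJ\Bigl(\Delta;\bigl(\textstyle\sum_j\mathfrak a_j\bigr)^{\alpha/M}\Bigr)
 =\displaystyle\sum_{\sum c_j=\alpha/M}
 \cJ\Bigl(\Delta;\textstyle\prod_j\mathfrak a_j^{c_j}\Bigr).
\]
The values of \(v\) and \(v'\) on each product add up to at least
\(\alpha\). One of the two tests therefore shows that its multiplier
ideal is nontrivial at \(\eta\). So the left side is nontrivial at
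\(\eta\), and some divisorial test \(v''\) satisfies
\((\alpha/M)\,v''(\mathfrak a_j)\ge A(v'')\) for all \(j\). Rescale it
so that \(A(v'')=\alpha\).
\end{proof}

The functional in the next proof, and the use of initial exponents and
Brunn--Minkowski to control its center, come from \cite{OAI}. We need a
boundary and many points, so we give the whole argument.

\begin{Proposition}\label{prop:cut}
Let \((Y,\Delta)\) be klt at \(\eta\), let \(q\ge1\), and let \(D\) be
an ample \(\QQ\)-divisor such that
\[
 D^d\cdot V>r\,\nu^d(1+1/d)^d
\]
for every subvariety \(V\supset Z\) of dimension \(d>q\). There is an
effective \(\Theta\sim_\QQ D\) such that \(\Delta+\Theta\) is
admissible, and either it is concentrated or \(d(\Delta+\Theta)\le q\).
\end{Proposition}

\begin{proof}
Write \(D=\tau_0H\) with \(H\) very ample. Let \(B_d\) be the least
\(H\)-degree of a \(d\)-dimensional subvariety containing \(Z\). Fix
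\(0<\tau<\tau_0\) and \(\delta>0\) with
\begin{equation}\label{eq:slack}
 (1-\nu\delta)\,\tau\,(B_d/r)^{1/d}>\nu(1+1/d)\qquad(d>q).
\end{equation}
Put \(R_k=\HH^0(Y,kH)\) and \(\rho_k=\dim R_k\). For a test \(v\) and a
basis \(\mathbf s=(s_j)\) of \(R_k\), set
\[
 \Phi_k(v,\mathbf s)=\frac1{\rho_k}\sum_j
 \exp\Bigl(\frac{A(v)}\tau-\frac{v(s_j)}k\Bigr),
 \qquad\phi_k=\inf_{v,\mathbf s}\Phi_k(v,\mathbf s)\le1.
\]

\emph{Step 1: the infimum is attained.}
Choose a point \(x\in Z\) where \((Y,\Delta)\) is klt. The threshold of
a function at \(x\) is at least the inverse of its multiplicity. Hence
there is \(c_0>0\) with \(v(s)\le c_0A(v)\mult_xs\) for all tests and
sections. As \(kH\) separates \(k\)-jets, the sections with
\(\mult_xs>k/(2c_0\tau)\) have codimension at least \(c_1\rho_k\), where
\(c_1>0\) is independent of \(k\). Consequently
\begin{equation}\label{eq:coercive}
 \Phi_k(v,\mathbf s)\ge c_1\exp\bigl(A(v)/2\tau\bigr).
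\end{equation}
For a fixed basis, take a log resolution of \(\Delta+\sum\divv(s_j)\).
Retracting a test to a monomial valuation on this model preserves the
\(v(s_j)\), does not increase \(A\), and does not shrink the center. We
are then minimizing over finitely many cones, and \eqref{eq:coercive}
gives a minimum. The variety of bases has a finite stratification with
simultaneous log resolutions, on whose strata the cones, multiplicities
and discrepancies are constant. So this minimum takes finitely many
values, and \(\phi_k\) is attained.

Fix a minimizing pair, with \(v\) monomial on a log resolution as above.
Let \(V\) be the center of \(v\), and \(d=\dim V\). We take \(k\) large
in a sequence along which \(\phi_k\) tends to its lower limit, which is
at least \(c_1\).

\emph{Step 2: every adapted basis gives an admissible divisor.}
Let \(\mathfrak F\) be the projective variety of complete flags
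\(U_1\subset U_2\subset\cdots\subset R_k\) refining the filtration by
\(v\). If \(s_j\in U_j\setminus U_{j-1}\), then \(\lambda_j=v(s_j)\)
does not depend on any choice, and \((v,\mathbf s)\) is again
minimizing. The original basis is of this form, up to order. Put
\[
 w_j=\frac{\exp(-\lambda_j/k)}{\sum_i\exp(-\lambda_i/k)},\qquad
 \Theta_{\mathbf s}=\frac\tau k\sum_jw_j\divv(s_j).
\]
For a test \(v'\) and \(\varepsilon>0\), Lemma~\ref{lem:sum} gives
\[
 \phi_k\le\frac1{\rho_k}\sum_j\exp\Bigl(
 \frac{A(v)+\varepsilon A(v')}\tau
 -\frac{\lambda_j+\varepsilon v'(s_j)}k\Bigr).
\]
Differentiating at \(\varepsilon=0\), and also differentiating along the
ray of \(v\), we obtain
\begin{equation}\label{eq:stationary}
 v'(\Theta_{\mathbf s})\le A(v'),\qquad v(\Theta_{\mathbf s})=A(v).
\end{equation}
Thus \(\Delta+\Theta_{\mathbf s}\) is admissible and has the lc center
\(V\). If \(d\le q\), we keep the original basis and go to Step 5.
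Assume now that \(d>q\).

\emph{Step 3: vanishing at general points of \(V\).}
Take general \(z_1,\ldots,z_r\in V\), with points \(y_i\) and
coordinates \((u,t,\zeta)\) as before \eqref{eq:perturb}. Use frames
pulled back from \(Y\). Order the monomials \(u^\alpha t^\beta\zeta^\gamma\)
at all the \(y_i\) by the following criteria in turn: the \(u\)-weight,
the degree \(|\gamma|\), the index \(i\), the pair \((\alpha,\beta)\) in
a fixed well-order, and the lexicographic order of \(\gamma\). The
\emph{initial term} of a section is the least monomial in its \(r\)
Taylor series. Sections in \(R_k\) have exactly \(\rho_k\) different
initial terms, and these define a flag in \(\mathfrak F\). Let \(o_j\)
be the degree \(|\gamma|\) belonging to its \(j\)-th step. We claim that
\begin{equation}\label{eq:moment}
 \frac\tau k\sum_jw_jo_j>d.
\end{equation}

For \(\theta=(i,\alpha,\beta)\), let \(P_\theta(l)\subset\NN^d\) be the
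set of \(\gamma\) such that \(u^\alpha t^\beta\zeta^\gamma\) at \(y_i\)
is an initial term in \(R_l\). Let \(G_i(h)\) be the set of \(\gamma\)
for which some \(\sigma\in R_h\), restricted to \(V\), has initial
exponent \(\gamma\) at \(z_i\) and order at least \(|\gamma|\) at all
\(r\) points. The part of such a \(\sigma\) of \(u\)-weight zero is a
series in \(\zeta\) alone. Multiplication therefore gives
\begin{equation}\label{eq:sumset}
 P_\theta(l)+G_i(h)\subset P_\theta(l+h).
\end{equation}

Filter \(R_h|_V\) by the least order at the \(r\) points. This shows
\(\sum_i|G_i(h)|\ge\dim R_h|_V\). The tuple of points is general in
\(V^r\), so by symmetry all \(|G_i(h)|\) have the same value \(G\). A
general projection of \(V\) onto a hypersurface in \(\PP^{d+1}\) gives
\[
 rG\ge\binom{h+d+1}{d+1}-\binom{h+d+1-B_d}{d+1}
 =(1+o(1))\frac{B_dh^d}{d!},
\]
uniformly in \(V\). Also \(G_i(h_0)\supset\{0,1\}^d\) for
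\(h_0=r(\nu+1)\), since \(h_0H\) separates \(d\)-jets at \(r\) points.

Put \(h=\lfloor\delta k\rfloor\), \(k'=k-h-h_0\), and
\(\xi_\theta=(|P_\theta(k)|/G)^{1/d}\). By \eqref{eq:sumset}, the set
\(P_\theta(k)\) contains \(P_\theta(k')+G_i(h)+\{0,1\}^d\). If
\(P_\theta(k')\) is nonempty, the Brunn--Minkowski inequality for unions
of unit cubes gives
\(|P_\theta(k)|^{1/d}\ge|P_\theta(k')|^{1/d}+G^{1/d}\). Since
\((1-x)^d\le1/(1+dx)\) on \([0,1]\), in every case
\[
 |P_\theta(k')|\le|P_\theta(k)|\,\frac{\xi_\theta}{\xi_\theta+d}.
\]
Let \(\bar\xi\) be the average of \(\xi_\theta\) over the steps of the
flag, with the weights \(w_j\). Evaluate \(\Phi_{k'}\) on the test
\((k'/k)v\) and a basis with distinct initial terms. The last inequality
and Jensen's inequality give
\[
 \rho_{k'}\phi_{k'}\le\rho_k\phi_k\,\frac{\bar\xi}{\bar\xi+d}.
\]
By the choice of \(k\), the ratio \(\rho_{k'}\phi_{k'}/\rho_k\phi_k\) is
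at least \((1-\delta)^\nu-o(1)\ge1-\nu\delta-o(1)\). Hence
\(\bar\xi\ge d(1-\nu\delta)/(\nu\delta)-o(1)\).

Comparison with a simplex of the same volume shows that the mean of
\(|\gamma|\) over a finite nonempty \(P\subset\NN^d\) is at least
\(\frac d{d+1}(d!\,|P|)^{1/d}-\frac d2\). Therefore
\[
 \frac\tau k\sum_jw_jo_j
 \ge\frac\tau k\,\frac d{d+1}\,\bar\xi\,(d!\,G)^{1/d}-o(1)
 \ge d\,\frac{(1-\nu\delta)\,\tau\,(B_d/r)^{1/d}}{\nu(1+1/d)}-o(1).
\]
All error terms are independent of \(v\), so \eqref{eq:slack} proves
\eqref{eq:moment}.

\emph{Step 4: specialization.}
Let \(\mathfrak b_j\) be the base ideal of \(U_j\). For the flag of Step
3 and small \(\varepsilon\), we have
\(v_{z_i,\varepsilon}(\mathfrak b_j)\ge\lambda_j+\varepsilon o_j\) for
all \(i,j\). By \eqref{eq:perturb}, \eqref{eq:stationary} and
\eqref{eq:moment}, the triple
\((Y,\Delta,\prod\mathfrak b_j^{\tau w_j/k})\) is lc at none of the
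\(z_i\). By (S) and the properness of \(\mathfrak F\), some flag in
\(\mathfrak F\) has the same property at \((x_1,\ldots,x_r)\in V^r\).
For a basis adapted to that flag, \(\Delta+\Theta_{\mathbf s}\) is lc at
none of the \(x_i\). It is admissible by Step 2, hence concentrated.

\emph{Step 5: rational coefficients.}
On a log resolution, admissibility and the vanishing of given log
discrepancies are rational polyhedral conditions on the coefficients of
\(\Theta_{\mathbf s}\). Failing to be lc at a point is an open
condition. So the coefficients may be replaced by nearby rational
numbers. Since \(\tau<\tau_0\), adding a multiple of a general member of
\(|H|\) gives the class \(D\).
\end{proof}

\section{Zariski Decomposition and Direct Images}

We now prove the degree bound on a fibered surface. It does not involve
the genus of the fibers or the boundary.

\begin{Proposition}\label{prop:surface}
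Let \(\pi:S\to C\) be a smooth projective surface over a curve, with a
section \(\Gamma\) and fiber class \(F\). Let \(H\) be a nef divisor
with \(H\cdot F\ge1\), and put \(e=H\cdot\Gamma\). Let
\[
 A\equiv\ell H+J+\Delta
\]
be a divisor, where \(\ell\) is rational, \(J\) is a nef
\(\QQ\)-divisor, and \(\Delta\) is a \(\QQ\)-divisor with coefficients
in \([0,1)\). Let \(1\le c\le\ell-1\). If \(Q\) is a locally free
quotient of \(\pi_*\OO_S(K_{S/C}+A)\), of rank at most \(c\), through
which restriction to \(\Gamma\) factors, then
\[
 \deg Q\ge\min\Bigl\{\frac{\ell-1}2,\ \ell-1-c\Bigr\}\,e.
\]
\end{Proposition}

Put \(\mu=H\cdot F\) and \(\theta=(\ell-1)/\mu\). Let \(1-\gamma\) be
the coefficient of \(\Gamma\) in \(\Delta\), so that \(0<\gamma\le1\).
Let \(b_0\) be the infimum of the \(b\ge0\) for which
\(\theta H+bF-\gamma\Gamma\) is big. Fix a rational \(b>b_0\). The class
\(P=\theta H+bF\) is nef and big. Consider the Zariski decompositions
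\begin{equation}\label{eq:zariski}
 P-x\gamma\Gamma=P_x+N_x,\qquad0\le x\le1.
\end{equation}
By \cite[Proposition 2.1]{KLM}, the divisor \(N_x\) does not contain
\(\Gamma\). It increases from \(N_0=0\) and is continuous and piecewise
linear with rational coefficients. By \cite[Theorem 6.4]{LM}, the
function \(P_x\cdot\Gamma\) is concave and nonnegative, and
\begin{equation}\label{eq:volume}
 I:=\int_0^1(P_x\cdot\Gamma)\,dx
 =\frac{P^2-\vol(P-\gamma\Gamma)}{2\gamma}.
\end{equation}

\begin{Lemma}\label{lem:average}
We have \(\deg Q+cb\ge(\ell-\theta)e+I-e/\mu\).
\end{Lemma}

\begin{proof}
\emph{Step 1: base change.}
Let \(C'\to C\) be finite, let \(S'\) be a resolution of
\(S\times_CC'\), and let \(\psi:S'\to S\) be the induced map. Put
\(A'=\psi^*A-\lfloor\psi^*\Delta\rfloor\) and
\(\Delta'=\{\psi^*\Delta\}\). The direct image of \(K_{S'/C'}+A'\) is a
subsheaf of full rank in the pullback of \(\pi_*\OO_S(K_{S/C}+A)\)
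\cite[Lemma 3.2]{Vie}. Replace \(Q\) by the image of this subsheaf in
its pullback. Pull back \eqref{eq:zariski}, and move the vertical part
of \(x\gamma\psi^*\Gamma\) into \(N_x\). The numbers \(\mu,\gamma\) are
unchanged, \(e,b,I\) are multiplied by \(\deg\psi\), and \(\deg Q\)
becomes at most \(\deg\psi\deg Q\).

We may thus assume that \(b\) is an integer and that the horizontal
components of \(\Delta+N_1\) are sections. We may also assume that
\(\Gamma\), \(\Delta\), \(N_1\) and the reducible fibers have snc
support. From now on we use only that \(P_x\) is nef and big and that
\(N_x\) has the properties listed after \eqref{eq:zariski}.

\emph{Step 2: vertical corrections.}
Call a vertical curve \emph{null} if it has \(H\)-degree zero. The null
curves fill no fiber, so their intersection matrix is negative definite.
For an effective horizontal divisor \(\Sigma\), let
\(\widehat\Sigma\ge\Sigma\) be obtained by adding the combination of
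null curves which makes it orthogonal to all of them. Then
\(0\le\widehat\Sigma\cdot G\le\Sigma\cdot F\) for every vertical curve
\(G\). Since \((\widehat\Gamma-H/\mu)\cdot F=0\), the Hodge index
theorem gives
\begin{equation}\label{eq:hodge}
 \widehat\Gamma\cdot\Gamma=\widehat\Gamma^2\le2e/\mu.
\end{equation}
Let \(\Sigma_x\) be the horizontal part of \(N_x\). For
\(x,y\in[0,1]\) put
\[
 \Theta_{x,y}=\Delta+y\gamma\widehat\Gamma+\widehat\Sigma_x,\qquad
 L_{x,y}=A+bF-\Theta_{x,y}.
\]
We have \(\Sigma_x\cdot F<P\cdot F=\ell-1\). Hence \(L_{x,y}\) is
\(\pi\)-nef and \(\pi\)-big.

The vertical divisor
\(U_x=x\gamma\Gamma+N_x-x\gamma\widehat\Gamma-\widehat\Sigma_x\) has
nonnegative coefficients on curves that are not null. For null \(G\) it
satisfies \(U_x\cdot G=-P_x\cdot G\le0\). So it is effective, by
negative definiteness. Since
\(L_{x,x}\equiv(\ell-\theta)H+J+P_x+U_x\), every section \(R\) satisfies
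\begin{equation}\label{eq:diagonal}
 L_{x,x}\cdot R\ge0,\qquad\text{and}\qquad
 L_{x,x}\cdot\Gamma\ge(\ell-\theta)e+P_x\cdot\Gamma.
\end{equation}

\emph{Step 3: a filtration.}
For an effective sum of sections \(T\) and a section \(R\), put
\[
 \cE(T)=\pi_*\OO_S(K_{S/C}+A+bF-T),\qquad
 \delta(R\mid T)=\deg\bigl(\cE(T)/\cE(T+R)\bigr).
\]
Suppose that \(x,y\) are rational and \(T+R\le\Theta_{x,y}\), with
equality along \(R\). By (V), the subsheaf
\(\pi_*\OO_S(K_{S/C}+A+bF-\lfloor\Theta_{x,y}\rfloor+R)\) of \(\cE(T)\)
surjects onto the restriction of this line bundle to \(R\). That
restriction has degree \((L_{x,y}+\{\Theta_{x,y}\})\cdot R\). Thus
\(\cE(T)/\cE(T+R)\) is a line bundle, and
\begin{equation}\label{eq:jump}
 \delta(R\mid T)\ge L_{x,y}\cdot R.
\end{equation}

Let \(x\) increase from \(0\) to \(1\), and record each time that a
horizontal coefficient of \(\Delta+N_x\) reaches a new positive integer.
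This gives times \(0<x_1\le\cdots\le x_s\le1\) and sections
\(R_1,\ldots,R_s\) different from \(\Gamma\), possibly repeated. Put
\(x_0=0\), \(x_{s+1}=1\), \(T^j=R_1+\cdots+R_j\), and
\[
 g_j=\delta(\Gamma\mid T^j),\qquad
 \delta_j=\delta(R_j\mid T^{j-1}+\Gamma).
\]
By \eqref{eq:jump} with \(y=1\), together with \eqref{eq:hodge} and
\eqref{eq:diagonal},
\begin{equation}\label{eq:gj}
 g_j\ge(\ell-\theta)e+P_x\cdot\Gamma-2(1-x)e/\mu
 \qquad(x_j\le x\le1).
\end{equation}
The line bundles defining the \(g_j\) are nested, so
\(g_{j-1}\ge g_j\).

Next apply \eqref{eq:jump} to \(R_j\) at \(x=x_j\), once with \(y=0\)
and once with \(y=1\). As \(L_{x,y}\) is affine in \(y\),
\[
 (1-x_j)\,\delta(R_j\mid T^{j-1})+x_j\delta_j
 \ge L_{x_j,x_j}\cdot R_j\ge0.
\]
Computing the degree of \(\cE(T^{j-1})/\cE(T^j+\Gamma)\) in two orders
gives \(\delta(R_j\mid T^{j-1})=\delta_j+g_{j-1}-g_j\). Hence
\begin{equation}\label{eq:deltaj}
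 \min\{\delta_j,0\}\ge-(1-x_j)(g_{j-1}-g_j).
\end{equation}
Finally, \(\cE(T^s+\Gamma)\) is nef. Indeed, it contains the direct
image of \(K_{S/C}+A+bF-\lfloor\Delta+\gamma\Gamma+N_1\rfloor\) with
full rank. That sheaf is nef by (V), because \((\ell-\theta)H+J+P_1\) is
nef and big.

\emph{Step 4: summation.}
Twist \(Q\) by the divisor of degree \(b\), and filter it by the images
of
\[
 \cE(0)\supset\cE(\Gamma)\supset\cE(T^1+\Gamma)\supset\cdots
 \supset\cE(T^s+\Gamma).
\]
Restriction to \(\Gamma\) factors through \(Q\), so the first graded
piece has degree \(g_0\). The next ones are quotients of line bundles of
degrees \(\delta_j\), and the last is a quotient of a nef bundle. By
\eqref{eq:deltaj},
\[
 \deg Q+cb\ge g_0-\sum_{j=1}^s(1-x_j)(g_{j-1}-g_j)
 =\sum_{j=0}^s(x_{j+1}-x_j)\,g_j.
\]
Integrating \eqref{eq:gj} over the intervals \([x_j,x_{j+1}]\) finishes
the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:surface}]
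Write \(\ell'=\ell-1\), and let \(b\) decrease to \(b_0\). We claim that
\begin{equation}\label{eq:two-bounds}
 I\ge\frac{\ell'}2\Bigl(\frac e\mu+b\Bigr)-o(1),\qquad
 I\ge\ell'b-o(1).
\end{equation}
If \(b_0=0\), both follow from concavity, which gives
\(I\ge P\cdot\Gamma/2\ge\theta e/2\). If \(b_0>0\), then
\(\vol(P-\gamma\Gamma)\to0\). Since \(P-\gamma\Gamma\) is big, we have
\(P\cdot H\ge\gamma e\), and so
\[
 P^2=\theta\,P\cdot H+\ell'b\ge\gamma\theta e+\ell'b.
\]
Also \(P^2\ge2\ell'b\). Now \eqref{eq:two-bounds} follows from
\eqref{eq:volume}.

Lemma~\ref{lem:average} gives \(\deg Q\ge\ell'(1-1/\mu)e+I-cb\). Put
\(\kappa=\min\{\ell'/2,\ell'-c\}\). If \(c\le\ell'/2\), use the first
bound in \eqref{eq:two-bounds}. Otherwise use the convex combination of
the two bounds in which \(b\) has coefficient \(c\). In both cases
\(I-cb\ge\kappa e/\mu-o(1)\). Since \(\kappa\le\ell'\), we conclude that
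\(\deg Q\ge\kappa e\).
\end{proof}

\section{Proof of the Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Replace \(C\) by a cover, rational if \(g=0\) and \'etale otherwise.
This preserves the hypothesis and the ratio \(\deg Q/e\), so we may
assume \(e\ge4n+8\).

Let \(Y=X\times C\), with projection \(\pi\) to \(C\) and fiber \(F\),
and let \(\Gamma\) be the graph of \(p\). Put \(r=3ne\), and fix a
divisor \(B_0\) on \(C\) of degree \(e+2n+4\). Let \(\Lambda\) be the
image of the restriction map
\[
 \HH^0(Y,K_Y+mL+\pi^*B_0)=W\otimes\HH^0(C,K_C+B_0)
 \longrightarrow\HH^0(C,p^*N+K_C+B_0).
\]
Choose \(x_1,\ldots,x_r\in\Gamma\) general. If a nonzero member of
\(\Lambda\) vanishes at all of them, then \(\dim\Lambda>r\).

Let \(q\) attain the minimum defining \(T_n\), and put
\(\sigma=q+n^{2/3}\). Define \(D_d=u_dL+a_dF\), for \(d=0\) and
\(3\le d\le q\), with rational coefficients slightly larger than the
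following numbers:
\[
 \begin{array}{c|c|c}
  d&u_d&a_d\\ \hline
  0&(n+1)\bigl(6n^2(n+1)\bigr)^{1/q}&e/(2n)\\
  3&3\sqrt6\,n^{2/3}&e/(2n^{1/3})\\
  4\le d\le q&d\,(6n^2)^{1/(d-1)}&e/(2n).
 \end{array}
\]
Their sum \(tL+aF\) satisfies
\begin{equation}\label{eq:budget}
 t<T_n-\sigma,\qquad a<e,\qquad2(n-1)(a+1)\le\sigma e.
\end{equation}
A subvariety \(V\supset\Gamma\) of dimension \(d\) dominates \(C\), so
\((uL+\alpha F)^d\cdot V\ge du^{d-1}\alpha\) for \(u,\alpha>0\). Hence
\[
 D_d^d\cdot V>rd^d\quad(3\le d\le q),\qquad
 D_0^d\cdot V>rd\,(n+1)^d\quad(d>q).
\]
Note that \(d>(1+1/d)^d\) for \(d>q\). Apply
Proposition~\ref{prop:cut} with \(Z=\Gamma\) and \(D=D_0\). Then apply
Lemma~\ref{lem:AS} with \(D_d\), as long as the divisor is not
concentrated and its smallest center has dimension \(d\ge3\). Each
\(D_d\) is used at most once. After adding general members of the unused
classes, we obtain an admissible \(\Theta\equiv tL+aF\) which is
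concentrated or has \(d(\Theta)\le2\).

\emph{Case 1: \(\Theta\) is concentrated.}
For small \(\varepsilon\), the divisor \(\Delta=(1-\varepsilon)\Theta\)
is still lc at none of the \(x_i\), and it is klt at some point
\(x_0\in\Gamma\). Apply Section 3 again, now with \(Z=\{x_0\}\) and the
single marked point \(x_0\). No divisor is concentrated for these data.
Use Proposition~\ref{prop:cut} with \(q=1\) and
\(D=\frac{3n+4}2(L+F)\), and then, if needed, Lemma~\ref{lem:AS} with
\(D=\frac32(L+F)\). This makes \(x_0\) an lc center, at an additional
cost of at most \(\frac{3n+7}2(L+F)\).

After breaking ties, \(x_0\) is an isolated point of the non-klt locus,
and that locus contains \(x_1,\ldots,x_r\). By \eqref{eq:budget}, the
class \(mL+\pi^*B_0\) minus the boundary is ample. Nadel vanishing gives
a section of \(K_Y+mL+\pi^*B_0\) which vanishes at \(x_1,\ldots,x_r\)
and not at \(x_0\). Thus \(\dim\Lambda>r\).

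The restriction map factors through \(\HH^0(C,Q(K_C+B_0))\). This bundle
has no higher cohomology, since \(Q\) is globally generated.
Riemann--Roch gives
\[
 \deg Q>3ne-(n-1)\Bigl(\frac{3e}2+2n+4\Bigr)\ge(n+2)e,
\]
where we used \(g-1\le e/2\) and \(e\ge4n+8\).

\emph{Case 2: the smallest lc center \(V\supset\Gamma\) has dimension at
most two.}
Choose a divisor \(B\) on \(C\) of degree \(\lfloor a\rfloor+1\), and a
rational \(\ell\) with \(m-T_n+\sigma\le\ell<m-t\). Put
\(M=mL+\pi^*B\). Break ties, keeping \(M-\Theta-\ell L\) ample. On a log
resolution \(\psi:Y'\to Y\), write
\[
 K_{Y'}+E+\Delta'=\psi^*(K_Y+\Theta),\qquad
 \mathcal P=\psi^*(K_{Y/C}+M)-\lfloor\Delta'\rfloor,
\]
where \(E\) is the lc place over \(V\). We denote every projection to
\(C\) by \(\pi\). The positive part of \(-\lfloor\Delta'\rfloor\) is
exceptional, so \(\pi_*\OO_{Y'}(\mathcal P)\subset W\otimes\OO_C(B)\).
Moreover \(\mathcal P-E=K_{Y'/C}+\psi^*M-\lfloor\psi^*\Theta\rfloor\).
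By (V), there is an exact sequence
\begin{equation}\label{eq:lifting}
 0\longrightarrow\cK\longrightarrow\pi_*\OO_{Y'}(\mathcal P)
 \longrightarrow\pi_*\OO_E(\mathcal P)\longrightarrow0
\end{equation}
with \(\cK\) nef.

We now use Kawamata's subadjunction \cite{Kaw98}, in the form given by
Ambro \cite[Theorems 0.2 and 3.1]{Amb}. After further blowing up,
\(E\to V\) factors as \(f:E\to S\) followed by a resolution \(S\to V\),
and
\[
 (K_Y+\Theta)|_S\sim_\QQ K_S+B_S+J_S.
\]
Here \(J_S\) is nef, and the discriminant \(B_S\) has snc support and
descends to \(S\). Since \((S,\{B_S\})\) is klt, inversion of adjunction
shows that \(\Delta'|_E-f^*\lfloor B_S\rfloor\) has coefficients less
than one. Equivalently,
\begin{equation}\label{eq:floors}
 \lfloor\Delta'\rfloor|_E\le f^*\lfloor B_S\rfloor.
\end{equation}
The center \(V\) is normal at the generic point of \(\Gamma\), so
\(\Gamma\) lifts to a section of \(S\to C\). Near that point \(B_S\) is
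effective with coefficients less than one, by \cite{Kaw98} and the
uniqueness of the lc place.

Put \(A=(K_Y+M)|_S-K_S-\lfloor B_S\rfloor\) and
\(\cE=\pi_*\OO_S(K_{S/C}+A)\). Then
\[
 A\equiv\ell L|_S+J+\{B_S\}
\]
with \(J\) nef. By \eqref{eq:floors}, \(\cE\) is a subsheaf of
\(\pi_*\OO_E(\mathcal P)\). Let \(\cW\) be its preimage in
\eqref{eq:lifting}. Let \(Q_1\subset Q_2\subset Q(B)\) be the images of
\(\cK\) and \(\cW\), and let \(Q'\) be \(Q_2/Q_1\) modulo torsion. Both
\(Q(B)\) and \(\cK\) are nef, so
\[
 \deg Q+(n-1)\deg B\ge\deg Q_2\ge\deg Q'.
\]
The bundle \(Q'\) is a quotient of \(\cE\) of rank at most \(n-1\). The
support of \(\lfloor B_S\rfloor\) does not contain \(\Gamma\). Hence
restriction of \(\cE\) to \(\Gamma\) agrees generically with evaluation,
and it factors through \(Q'\).

If \(S=\Gamma\), then \(Q'=\cE\) has degree at least \(\ell e\). If
\(S\) is a surface, Proposition~\ref{prop:surface} applies with
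\(H=L|_S\) and \(c=n-1\). In either case \eqref{eq:budget} gives
\[
 \deg Q\ge\min\Bigl\{\frac{\ell-1}2,\ \ell-n\Bigr\}e-\frac{\sigma e}2
 \ge\min\Bigl\{\frac{m-T_n-1}2,\ m-T_n-n\Bigr\}e.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that \(2g-2<e\), and take \(Q\) from Lemma~\ref{lem:upper}. For
\(m\ge T_n+2n+5\), the minimum in Theorem~\ref{thm:height} is \(n+2\).
We reach the contradiction
\[
 (n+2)e\le\deg Q\le2g-2+(n+1)e<(n+2)e.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lines}]
For \(m>T_n+(3n+7)/2\), the minimum in Theorem~\ref{thm:height} is at
least \((n+3)/2\). If \(2g-2<e\) and \(p(C)\not\subset X_1\), then
Lemma~\ref{lem:upper} gives \(\deg Q<(n+3)e/2\), which is impossible.
Finally, \(T_n+(3n+7)/2=(5/2+o(1))n\) is less than \(3n+1\) for all
large \(n\).
\end{proof}

\begin{Remark}
We do not prove the exact bound \(3n+1\) in small dimension, nor for
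curves contained in \(X_1\). Apart from a constant, the whole error term
comes from the cost \eqref{eq:budget} of reaching a center of dimension
two. On \(\PP^n\times C\) the corresponding cost in \(L\) is \(n-1\).
\end{Remark}

\end{document}
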